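# Typical minimal Lagrangians and finite area rigidity in products of hyperbolic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count minimal Lagrangian surfaces of all genera by area in a product $X\times Y$ of closed hyperbolic surfaces, and we describe a typical one. If $X$ and $Y$ are incommensurable, a typical surface equidistributes. Otherwise it concentrates on a totally geodesic surface of least area, even when only primitive surfaces are counted. This answers a problem of Lowe, Marques and Neves. We also prove their conjecture that the areas of finitely many minimal Lagrangians determine the Kähler–Einstein metric.

## 1. Introduction

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $X,Y$ be hyperbolic structures on $\Sigma$. Let $\mathcal L$ be the set of $\pi_1$-injective minimal Lagrangian immersions of closed connected orientable surfaces of genus at least two into $(X\times Y,\omega_X-\omega_Y)$, up to reparametrization. Call $L\in\mathcal L$ *primitive* if it does not properly cover another element. Put
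$$\mathcal I(A)=\{L\in\mathcal L \text{ primitive}: A-1<\operatorname{area}(L)<A\}.$$
Let $\mu_L$ be the normalized area measure of $L$, lifted to the bundle of Lagrangian planes, and let $\mu_A$ be the average of $\mu_L$ over $\mathcal I(A)$.

**Previous results.** Lowe, Marques and Neves [LMN] proved that for each *fixed* genus $k$ that occurs, the number of $L$ of area at most $A$ is asymptotic to an explicit multiple of $A^{6k-6}$. They also proved that the areas of *all* genus $g$ Lagrangian classes determine a Kähler–Einstein metric on $\Sigma\times\Sigma$. They left two questions.

* **Problem.** Describe the weak-* limits of $\mu_A$.
* **Conjecture.** Finitely many genus $g$ areas determine the Kähler–Einstein metric.

They proved the analogue of the conjecture for normalized measured laminations.

The closest results allowing all genera concern closed hyperbolic 3-manifolds. Kahn and Marković [KM1] counted surface subgroups by genus, up to exponential factors. Calegari, Marques and Neves [CMN] counted nearly geodesic minimal surfaces by area. Kahn, Marković and Smilga [KMS] proved that nearly geodesic surfaces, ordered by genus, concentrate on the totally geodesic locus when it is nonempty. They conjectured that only the totally geodesic surfaces of least genus contribute, and they expect the same in other locally symmetric spaces.

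**New results.** Call $X$ and $Y$ *commensurable* if they have a common finite cover as Riemann surfaces. This holds exactly when $\mathcal L$ contains a totally geodesic surface. In that case let $A_{\min}$ be the least area of such a surface, and let $T_1,\dots,T_r$ be those of that area. Otherwise put $A_{\min}=\infty$.

**Theorem A.** *Let $N(A)$ denote either $\#\mathcal I(A)$ or $\#\{L\in\mathcal L:\operatorname{area}(L)\le A\}$. Then*
$$\log N(A)\sim\frac{A\log A}{4\pi}\qquad\text{and}\qquad\lim_{A\to\infty}\frac Ae\,N(A)^{-4\pi/A}=A_{\min}.$$

Corollary 5.1 extends the second count to arbitrary product metrics.

The graphs of orientation-preserving isometries $T_xX\to T_yY$ form a circle bundle of Lagrangian planes over $X\times Y$. Let $\mu_{\rm Haar}$ be its homogeneous probability measure. It projects to normalized volume on $X\times Y$.

**Theorem B.** *Let $\mathcal M=\{\mu_{\rm Haar}\}$ if $X,Y$ are incommensurable, and $\mathcal M=\{\mu_{T_1},\dots,\mu_{T_r}\}$ otherwise. For each neighbourhood of $\mathcal M$, the proportion of $L\in\mathcal I(A)$ with $\mu_L$ outside it is exponentially small in $A$. In particular:*

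1. *If $X,Y$ are incommensurable, then $\mu_A\to\mu_{\rm Haar}$.*
2. *If they are commensurable, every limit of $\mu_A$ is a convex combination of the $\mu_{T_i}$.*
3. *If $X=Y$, then $\mu_A$ converges to the average over the graphs of the orientation-preserving isometries of $X$.*

Part 2 is the analogue for $X\times Y$ of the conjecture in [KMS]. When several $T_i$ tie and are not related by symmetries, we do not determine their weights.

**Theorem C.** *There is a finite set $\mathcal L_0$ of genus $g$ Lagrangian classes in $\Sigma\times\Sigma$ with the following property. If two Kähler–Einstein metrics, with possibly different Einstein constants, give the same least area to every class in $\mathcal L_0$, then they are isometric by a map homotopic to the identity.*

**Methods.** Theorems A and B (§§3–5) rest on a large deviation bound for labelled covers, whose rate is Shannon entropy. Labelling a surface by small cells is an idea from [KMS]. The sharp rate comes from a reduction to commuting permutations.

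The difficulty in Theorem C (§§6–7) is that area is asymptotically bilinear near the boundary of Teichmüller space. To leading order, scale can therefore be traded between the two factors and the Einstein constant. We remove one degeneracy by an exponentially accurate $C^1$ expansion of the area, and the other by an inequality from Minkowski geometry.

Throughout, $n=2g-2$, and $C,c$ are positive constants that may change from line to line.

## 2. Preliminaries

By Schoen [Sc] and Lee [Le] (see [LMN, §3]), elements of $\mathcal L$ correspond bijectively to pairs of orientation-preserving coverings $p:S\to X$, $q:S\to Y$, up to homotopy and reparametrization. The minimal Lagrangian has least area in its homotopy class, and both of its projections are coverings. We call their common degree $d$ the *degree* of $L$.

We use the following standard description; see [BMS]. Given hyperbolic metrics $\sigma,\rho$ on a closed surface $S$, isotope them so that the identity is minimal Lagrangian. Then $\rho=\sigma(b\cdot,b\cdot)$, where $b$ is a positive self-adjoint Codazzi tensor with $\det b=1$. The graph has area
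$$F(\sigma,\rho)=\int_S\operatorname{tr}b\,dA_\sigma .$$
The function $F$ on $\mathcal T(S)^2$ is smooth, symmetric, and invariant under the diagonal action of the mapping class group. The first variation of area gives
$$d_\sigma F(\dot\sigma)=\tfrac12\int_S\langle b^{-1},\dot\sigma\rangle\,dA_\sigma.\tag{2.1}$$
The two projections of the graph are harmonic, with Hopf differentials $\pm\Phi/4$. In coordinates $z=z_1+iz_2$ with $\Phi=dz^2$,
$$\begin{gathered}\sigma=\cosh^2u\,dz_1^2+\sinh^2u\,dz_2^2,\qquad \rho=\sinh^2u\,dz_1^2+\cosh^2u\,dz_2^2,\\ u>0,\qquad\Delta u=\sinh u\cosh u .\end{gathered}\tag{2.2}$$

We identify a hyperbolic metric with its Liouville current. From [LMN, §§3–4] we use
$$i(\sigma,\rho)\le F(\sigma,\rho)\le i(\sigma,\rho)+4\pi|\chi(S)|\tag{2.3}$$
and, for a current $\tau$, simple closed curves $\gamma,\delta$, and a Dehn twist $D_\gamma$ in either direction,
$$\big|i(D_\gamma^k\tau,\delta)-k\,i(\tau,\gamma)\,i(\gamma,\delta)\big|\le i(\tau,\delta),\qquad D_\gamma^k\tau/k\to i(\tau,\gamma)\gamma .\tag{2.4}$$

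Write $\partial_\gamma$ for the twist vector field on Teichmüller space. The cosine formula [Ke] expresses $\partial_\gamma\ell(\nu)$ as the total cosine of the crossing angles of $\gamma$ with $\nu$. In particular $|\partial_\gamma\ell(\nu)|\le i(\gamma,\nu)$.

**Lemma 2.1.** *For each $(\sigma,\rho)$ there is a measured lamination $\nu$ such that:*

1. $d_\sigma F(\cdot,\rho)=d_\sigma\ell(\nu)$;
2. $i(\nu,\gamma)\le\ell_\rho(\gamma)$ *for every closed curve $\gamma$;*
3. $c\le F(\sigma,\rho)-\ell_\sigma(\nu)\le4\pi|\chi(S)|$, *with $c>0$ universal.*

*Proof.* The pair $(\rho,b^{-1})$ consists of the metric and shape operator of an equivariant convex spacelike surface in $\mathbb R^{2,1}$, with third fundamental form $\sigma$. By Mess [Me], this surface lies in the invariant convex domain associated with $\sigma$ and a measured lamination $\nu$.

The domain is foliated by convex surfaces of constant curvature, and ours is a leaf [BBZ]. By [Be, Theorem 1.1 and §4], the length spectra of the leaves decrease towards the past and converge to $i(\nu,\cdot)$. This proves (2).

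Let $v\le v_0$ be the support functions of the surface and of the domain, restricted to the hyperboloid $\mathbb H$. Then (see [BSe])
$$b=\nabla^2v-vI,\qquad v_0(x)=\int\max(0,\langle x,\mathbf n_l\rangle)\,d\nu(l)+\text{linear},$$
where $\mathbf n_l$ is the unit normal of the leaf $l$ pointing away from a base point. The function $w=v_0-v\ge0$ descends to $S$. As distributions,
$$b=\mathbf n\otimes\mathbf n\,ds\,d\nu+wI-\nabla^2w.\tag{2.5}$$
Represent $\dot\sigma$ by a trace-free, divergence-free tensor. Since $b^{-1}=(\operatorname{tr}b)I-b$, formulas (2.1) and (2.5) give
$$d_\sigma F(\dot\sigma)=-\tfrac12\int\dot\sigma(\mathbf n,\mathbf n)\,ds\,d\nu .$$
This is the first variation of $\ell(\nu)$, proving (1).

The trace of (2.5) gives $F=\ell_\sigma(\nu)+2\int w$. At a maximum point of $w$, take a linear function $v_1\le v_0$ with equality at that point. Then $v_1-v$ also has a maximum there, and its Hessian is $wI-b$. Since $\det b=1$, we get $w\le1$.

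Finally, the complement of $\nu$ contains an embedded disc of radius $\frac12\log3$. On this disc $2w-\Delta w=\operatorname{tr}b\ge2$. Testing against a fixed bump function gives $\int w\ge c$. ∎

## 3. Upper bounds

Write $X=\Gamma\backslash\mathbb H$ and $Y=\Gamma'\backslash\mathbb H$. Let $Z\cong\Gamma'\backslash\mathrm{PSL}_2(\mathbb R)$ be the space of orientation-preserving local isometries $\mathbb H\to Y$. The group $\Gamma$ acts on $Z$ by precomposition.

The quotient $(\mathbb H\times Z)/\Gamma$ is the circle bundle of §1. Thus an invariant probability measure $\theta$ on $Z$, together with area on $\mathbb H$, defines a probability measure $\hat\theta$ on Lagrangian planes. Haar measure gives $\mu_{\rm Haar}$. An orbit of size $m$ gives a totally geodesic surface of degree $m$ and area $4\pi nm$, and every totally geodesic element of $\mathcal L$ covers one of these.

Fix standard generators $s_1,\dots,s_{2g}$ of $\Gamma$. Fix a ball $B\subset\mathbb H$ containing a fundamental domain and its translates by the generators, and a point $o$ in that domain.

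Let $L=(S,p,q)$ have degree $d$. Its *excess* is
$$\mathcal E(L)=\operatorname{area}(L)-4\pi nd=\int_S(\operatorname{tr}b-2)\,dA_\sigma\ge0 .$$
Let $V$ be the set of lifts $v:\mathbb H\to S$ of the covering $\mathbb H\to X$. It is a transitive $\Gamma$-set of size $d$. Put $f_v=q\circ v$, so that $f_{vs}=f_v\circ s$. Choose $z_v\in Z$ minimizing $\sup_B\operatorname{dist}(f_v,z_v)$, and put
$$\theta_L=\frac1d\sum_{v\in V}\delta_{z_v}.$$
Let $e_v$ be the integral of $(\operatorname{tr}b-2)\circ v$ over the 1-neighbourhood $B^+$ of $B$. Then $\sum_ve_v\le C\mathcal E(L)$.

**Lemma 3.1.**

1. *A lift $\tilde f_v:\mathbb H\to\mathbb H$ satisfies $\operatorname{diam}\tilde f_v(B)\le C(1+e_v)$.*
2. *$\sup_B\operatorname{dist}(f_v,z_v)\to0$ as $e_v\to0$, uniformly in $L$.*
3. *If $\mathcal E(L_j)/d_j\to0$ and $\theta_{L_j}\to\theta$, then $\theta$ is invariant and $\mu_{L_j}\to\hat\theta$.*

*Proof.* We have $\|df_v\|\le\operatorname{tr}b$. So some circle in $B^+$ surrounding $B$ has an image of length at most $C(1+e_v)$. Since $\tilde f_v$ is a homeomorphism, (1) follows.

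Consider the smooth metric $\mathfrak h=\sigma((I+b)\cdot,(I+b)\cdot)=e^{2u}|dz|^2$. It dominates $\sigma$ and has curvature in $[-\frac14,0]$. By (2.2), the function $\varphi=|\Phi|^2_{\mathfrak h}=e^{-4u}$ satisfies
$$\Delta_{\mathfrak h}\varphi\ge-\varphi,\qquad\varphi\,dA_{\mathfrak h}=(\operatorname{tr}b-2)\,dA_\sigma .$$
The mean value inequality on the universal cover gives $\sup_B\varphi\le Ce_v$. Hence $b\to I$ uniformly on $B$ as $e_v\to0$, and Arzelà–Ascoli gives (2).

Along a convergent sequence of such maps, the differentials converge weakly and their norms converge. So they converge in $L^2(B)$. In (3), all but $o(d_j)$ of the $e_v$ are $o(1)$. Thus for most $v$, the point $z_{vs}$ is close to $z_vs$, and $df_v$ is $L^2$-close to $dz_v$. Both conclusions follow, since the remaining $v$ carry area $o(d_j)$. ∎

The next lemma is the main counting estimate. Let $P$ be a set of $m$ labels. For each generator $s$ fix a relation $R_s\subset P\times P$ in which each label has at most $K$ partners on either side. Let $0<\epsilon<1/10$. A $P$-labelled $\Gamma$-set of size $d$ is *admissible* if, for each generator $s$, the labels of $v$ and $vs$ are $R_s$-related for all but $\epsilon d$ points $v$.

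**Lemma 3.2.** *The number of isomorphism classes of transitive admissible sets with $d_p$ points labelled $p$ is at most*
$$\Big(\prod_{p\in P}d_p!\Big)^{n}\exp\Big(Cd\big(\log K+\epsilon\log(m/\epsilon)\big)+o(d)\Big).$$
*Here $C$ depends only on $g$, and the $o(d)$ term only on $m$.*

*Proof.* Let $W$ denote any factor of the stated exponential form. Fix a labelling of $\{1,\dots,d\}$ with the given multiplicities. Its stabilizer has order $J=\prod d_p!$. A transitive action has at most $d$ automorphisms. So it suffices to bound the number of admissible actions on this labelled set by $J^{2g-1}W$.

Each generator $s$ has at most $JW$ possible images. Indeed, there are at most $W$ possibilities for the function $v\mapsto\text{label}(vs)$, and each comes from at most $J$ permutations. So the first $2g-2$ generators can be chosen in at most $J^{2g-2}W$ ways.

The last two, say $a$ and $a'$, must then have a prescribed commutator. For each $a$ for which a solution exists, fix one solution $a_0'$. For any other solution, $a''=(a_0')^{-1}a'$ commutes with $a$. Outside $2\epsilon d$ points, $a''$ respects a fixed relation with at most $K^2$ partners per label. It remains to bound the number of such commuting pairs $(a,a'')$ by $JW$.

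A commuting pair defines a labelled $\mathbb Z^2$-set, and each isomorphism class is realized by at most $J$ pairs. Choose a root in each orbit. There are at most $mk^2$ types of orbit of size $k$ with a labelled root. The number of multisets of types of total size $d$ is $e^{o(d)}$, because $\prod_k(1-x^k)^{-mk^2}$ converges for $|x|<1$. Given the multiset, propagate the labels from the roots along a spanning forest, specifying at most $3\epsilon d$ exceptional edges and their labels. This gives at most $W$ classes. ∎

Choose the lifts $\tilde f_v$ with $\tilde f_v(o)$ in a fixed compact set. Define $\gamma(v,s)\in\Gamma'$ by
$$\tilde f_v\circ s=\gamma(v,s)\,\tilde f_{vs}.$$
The $\Gamma$-set $V$ and these elements determine the conjugacy class of $\pi_1L$ in $\Gamma\times\Gamma'$, and hence determine $L$. By Lemma 3.1, $\gamma(v,s)$ has word length at most $C(1+e_v)$.

There are at most $C^{k+l}$ lists of $k$ words of total length at most $l$. Lemma 3.2 with one label bounds the number of connected degree $d$ covers of $X$ by $d!^nC^d$. Therefore
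$$\#\{L:\deg L=d,\ \operatorname{area}(L)\le A\}\le d!^n\,C^A.\tag{3.1}$$

For a probability measure $\theta$ on $Z$, define $H(\theta)=-\sum_z\theta(z)\log\theta(z)$ if $\theta$ is invariant and purely atomic, and $H(\theta)=\infty$ otherwise.

**Proposition 3.3.** *Let $h<H(\theta)$. There are a neighbourhood $\mathcal U$ of $\theta$ and $\epsilon_0>0$ such that, for large $d$,*
$$\#\{L:\deg L=d,\ \mathcal E(L)\le\epsilon_0d,\ \theta_L\in\mathcal U\}\le(d!\,e^{-hd})^n .$$

*Proof.* If $\theta$ is not invariant, Lemma 3.1 makes the set empty for suitable $\mathcal U$ and $\epsilon_0$. Assume $\theta$ is invariant.

We will choose a set $P\subset Z$ of $m$ points, a partition $\{Z_p\}_{p\in P}$ with $\theta$-null boundaries, relations $R_s$, and $\epsilon$. Label $v$ by the cell containing $z_v$. Call $v$ *good* if $f_v$ is within $\operatorname{inj}(Y)/4$ of its label on $B$. The choices will ensure:

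(∗) If $\mathcal U$ and $\epsilon_0\le\epsilon$ are small, then $V$ is admissible and all but $\epsilon d$ of its points are good.

Fix a lift $\mathbb H\to\mathbb H$ of each label, sending $o$ into a fixed fundamental domain of $\Gamma'$. For good $v$, choose $\tilde f_v$ near the lift of its label. If $v$ and $vs$ are both good, their labels then determine $\gamma(v,s)$. There are $O(\epsilon d)$ remaining entries, of total word length $O(\epsilon d)$. So each labelled set comes from at most $\exp(C\epsilon\log(1/\epsilon)d)$ surfaces.

Let $H_P=-\sum\theta(Z_p)\log\theta(Z_p)$. There are polynomially many vectors $(d_p)$, and $d_p/d$ is close to $\theta(Z_p)$. By Lemma 3.2 and Stirling's formula, it suffices to arrange (∗) together with
$$H_P-C\log K-C\epsilon\log(m/\epsilon)>h.\tag{3.2}$$

*Case $H(\theta)=\infty$.* Let $P$ be a maximal $\delta$-separated set, with $Z_p\subset B(p,2\delta)$. Relate $p$ to $p'$ when $\operatorname{dist}(ps,p')\le C_1\delta$, for a large fixed $C_1$. The generators act by bi-Lipschitz maps of a compact manifold, so $K$ is bounded independently of $\delta$. Lemma 3.1 gives (∗) for small $\delta$ and every $\epsilon$. As $\delta\to0$ we have $H_P\to\infty$. Choosing first $\delta$ and then $\epsilon$ gives (3.2).

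*Case $H(\theta)<\infty$.* Let $P$ be the set of atoms of mass at least $\tau$. It is invariant, and $m\le1/\tau$. Choose each $Z_p$ to be a neighbourhood of $p$. Let $R_s$ be the graph of $s$ on $P$, so that $K=1$. Lemma 3.1 gives (∗) with $\epsilon=\tau+1-\theta(P)$. As $\tau\to0$, we have $\liminf H_P\ge H(\theta)$ and
$$\epsilon\log\frac m\epsilon\le2\tau\log\frac1\tau+2\sum_{\theta(z)<\tau}\theta(z)\log\frac1{\theta(z)}\longrightarrow0 .$$
This gives (3.2). ∎

## 4. Primitive surfaces in every unit window

**Proposition 4.1.** *Let $L_0\in\mathcal L$ have area $A_0$ and Euler characteristic $-n_0$. For all large $A$,*
$$\#\mathcal I(A)\ge\lfloor A/A_0\rfloor!^{\,n_0}A^{-C}.$$

*Proof.* Let $S_0$ be the domain of $L_0$, with the two pulled-back metrics $\sigma,\rho$. A finite cover $S\to S_0$ gives a minimal Lagrangian $(p,q)$. For a simple closed $\sigma$-geodesic $\gamma\subset S$, let $L(S,j)=(p,q_j)$ be the minimal Lagrangian homotopic to $(p,q\circ D_\gamma^j)$.

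**Step 1: locality.** We claim that on unit balls far from $\gamma$, the lift of $q_j$ is $C^1$-close to the corresponding lift of $q\circ D_\gamma^j$, uniformly in $S$, $\gamma$ and $j$.

The lift of a minimal Lagrangian map is given by the Gauss map of the complete maximal surface in $\mathrm{AdS}^3$ bounded by the graph of its boundary map [BSc]. Complete maximal surfaces depend continuously, in $C^\infty_{\rm loc}$, on their boundary curves ([SST, Theorem A]; see also [LTW]). So it suffices to compare boundary maps.

Using $\pi_1S_0$, place the centre of the ball in a fixed compact subset of $\mathbb H$. Lift $D_\gamma^j$ to be the identity near it. The boundary map of this lift moves points only within the arcs cut off by the lifts of $\gamma$. These arcs are uniformly short when $\gamma$ is far away. The claim follows.

**Step 2: choice of a curve.** Cut $S_0$ along a nonseparating simple geodesic $\beta$ to obtain a surface $W$. Choose simple curves $\alpha,\alpha'\subset W$ meeting once, and put $\gamma_m=D_\alpha^m\alpha'$.

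In any hyperbolic metric, $\cosh(\ell(\gamma_m)/2)=a\cosh((m\ell(\alpha)+t)/2)$ for some $a>1$ and $t\in\mathbb R$. So $\ell(\gamma_m)$ is an affine function of $m$ plus a positive, exponentially small term. For large $m$, the product $\ell_\sigma(\gamma_m)\ell_\rho(\gamma_m)$ is therefore a quadratic polynomial plus a positive term tending to zero.

These products cannot all lie in one discrete subgroup of $\mathbb R$. Otherwise their third differences would eventually vanish, and so would the positive term. Hence we can fix $\gamma=\gamma_m$ so that the multiples of
$$\varpi=\ell_\sigma(\gamma)\ell_\rho(\gamma)$$
are $\frac1{10}$-dense modulo $A_0$.

**Step 3: gluing.** Let $W_M$ be a chain of $2M+1$ copies of $W$, with $\gamma$ in the middle copy. Closing up $W_M$ gives a cyclic cover $S_1$ of $S_0$.

Let $S_2$ be any connected degree $k$ cover of $S_0$ with a marked degree one lift of $\beta$. Cut $S_2$ along that lift and insert $W_M$, obtaining a connected cover $S$. We can fix $M$ so large that, for all $j$ and all $S_2$,
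$$\big|\operatorname{area}L(S,j)-\operatorname{area}L(S_1,j)-kA_0\big|<\tfrac1{10}.\tag{4.1}$$
Indeed, by Step 1 each minimizer can be changed in a collar of $\partial W_M$ so as to agree with $(p,q)$ on $\partial W_M$, at small cost in area. The result is homotopic to $(p,q\circ D^j_\gamma)$ relative to $\partial W_M$. Cutting and regluing turns the map on $S$ into competitors on $S_1$ and $S_2$, and conversely. The least area on $S_2$ is $kA_0$, so (4.1) follows.

**Step 4: hitting the window.** Put $F_j=\operatorname{area}L(S_1,j)$. By Lemma 2.1, $|\partial_\gamma F(\cdot,\rho)|\le\ell_\rho(\gamma)$, so $F_{j+1}-F_j\le\varpi$. By (2.3) and (2.4), $F_j/j\to\varpi$.

The nonnegative numbers $\varpi-(F_{j+1}-F_j)$ thus have Cesàro mean zero. So there are arbitrarily long and arbitrarily late blocks of indices on which their sum is less than $\frac1{10}$. On a long such block the $F_j$ are $\frac15$-dense modulo $A_0$. Fix one, late enough for Step 6. By (4.1), for each large $A$ there are $j$ in the block and $k=A/A_0+O(1)$ such that every $L(S,j)$ has area in $(A-1,A)$.

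**Step 5: counting the covers $S_2$.** Take $\beta$ as a standard generator of $\pi_1S_0$, and send it to a fixed $(k-1)$-cycle $a$ in the symmetric group on $k$ letters. By Frobenius's formula, the number of extensions to $\pi_1S_0$ is
$$k!^{\,n_0}\sum_\chi\frac{|\chi(a)|^2}{\chi(1)^{n_0}}\ge2\,k!^{\,n_0}.$$
An intransitive extension fixes the fixed point of $a$. By the same formula on $k-1$ letters and column orthogonality, there are at most $(k-1)!^{\,n_0}(k-1)\le k!^{\,n_0}$ of these. Dividing by the centralizer of $a$ gives at least $k!^{\,n_0}/k$ marked covers $S_2$.

A given cover $S\to X$ arises from only $O(k)$ of them. It factors through $S_0$ in boundedly many ways, and $W_M$ has $O(k)$ possible positions.

**Step 6: primitivity.** A fixed curve in the middle copy of $W$ that crosses $\gamma$ is stretched arbitrarily as $j\to\infty$. So for large $j$, independently of $S_2$, some point of $L(S,j)$ has
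$$\operatorname{tr}b>1+\max_{L_0}\operatorname{tr}b .$$
By Step 1, all such points lie within bounded distance of $\gamma$.

If $L(S,j)$ covers another surface with degree $l\ge2$, there are $l$ such points in one fibre of $p$. Hence $l\le C$. The number of degree $d$ covers of $X$ that factor in this way is at most
$$\sum_{l\mid d,\ 2\le l\le C}(d/l)!^{\,n}C^d\le d!^{\,n/2}C^d.$$
Since $nd=n_0k+O(1)$, this is negligible compared with $k!^{\,n_0}k^{-2}$. The proposition follows. ∎

## 5. Proofs of Theorems A and B

Put $D=A/(4\pi n)$. A surface of area at most $A$ has $d\le D$ and $\mathcal E\le4\pi n(D-d)$. By (3.1), for $0\le\epsilon<1$,
$$\#\{L:\operatorname{area}(L)\le A,\ d\le(1-\epsilon)D\}\le\exp\big((1-\epsilon)nD\log D+O(D)\big).\tag{5.1}$$

By the Ehrenpreis conjecture, proved by Kahn and Marković [KM2], for every $K>1$ there is a $K$-quasiconformal map between finite covers of $X$ and $Y$. Bounding the area of its graph by its energy gives $L_0\in\mathcal L$ with $A_0\le2\pi(1+K)n_0$. Proposition 4.1 then yields
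$$\log\#\mathcal I(A)\ge(1-o(1))\,nD\log D.\tag{5.2}$$
Together with (5.1), this proves the first assertion of Theorem A.

Let $m_0\le\infty$ be the least size of a $\Gamma$-orbit in $Z$, so that $A_{\min}=4\pi nm_0$. Every atom of an invariant probability measure has mass at most $1/m_0$. Hence $H(\theta)\ge\log m_0$. If $m_0<\infty$, equality holds exactly for the uniform measures on orbits of size $m_0$. There are finitely many of these, by (3.1).

Let $\mathcal K$ be a closed set of probability measures on $Z$, and choose $h_\theta<H(\theta)$ for each $\theta\in\mathcal K$. Cover $\mathcal K$ by finitely many neighbourhoods from Proposition 3.3, and let $h$ be the least $h_\theta$ used. Apply that proposition when $d>(1-\epsilon)D$, with $\epsilon$ small, and (5.1) otherwise. We obtain
$$\#\{L:\operatorname{area}(L)\le A,\ \theta_L\in\mathcal K\}\le\exp\big(nD(\log D-1-h)+o(D)\big).\tag{5.3}$$

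Taking $\mathcal K$ to be all measures, we may use any $h<\log m_0$. If $m_0<\infty$, Proposition 4.1 with $L_0=T_1$ gives the matching bound
$$\#\mathcal I(A)\ge\exp\big(nD(\log D-1-\log m_0)-O(\log D)\big).\tag{5.4}$$
This proves Theorem A.

We turn to Theorem B. By (5.1) and (5.2), for each $\epsilon>0$ all but an exponentially small proportion of $\mathcal I(A)$ satisfy $\mathcal E\le\epsilon d$.

Suppose $X,Y$ are incommensurable. Invariant measures on $Z$ correspond to measures on $\Gamma\backslash\mathrm{PSL}_2(\mathbb R)\times\Gamma'\backslash\mathrm{PSL}_2(\mathbb R)$ invariant under the diagonal subgroup. That subgroup is a maximal connected subgroup. By Ratner's theorem [Ra], an ergodic measure is Haar or is carried by a closed diagonal orbit. A closed orbit would give a finite orbit in $Z$. So Haar measure is the only invariant probability measure, and Lemma 3.1(3) proves the theorem in this case.

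Suppose $X,Y$ are commensurable. Let $\mathcal K$ be the complement of a small open neighbourhood of the minimizers of $H$. Then (5.3) holds with some $h>\log m_0$. Comparing with (5.4) and applying Lemma 3.1(3) proves the concentration statement.

If $X=Y$, then $m_0=1$ and the $T_i$ are the graphs of orientation-preserving isometries. The group of these isometries, acting on the second factor, preserves $\mu_A$ and permutes the $T_i$ transitively. So their weights are equal. ∎

**Corollary 5.1.** *Let $\sigma',\rho'$ be any smooth metrics conformal to $X,Y$, and put $v=(\operatorname{area}\sigma'+\operatorname{area}\rho')/n$. Let $N'(A)$ count the homotopy classes of elements of $\mathcal L$ whose least area for $\sigma'\oplus\rho'$ is at most $A$. Then*
$$\log N'(A)\sim\frac{A\log A}{v},\qquad\frac Ae\,N'(A)^{-v/A}\to vnm_0 .$$

*Proof.* Both product metrics are Kähler for the same complex structure. For each, the area form minus the Kähler form vanishes exactly on complex lines, with nondegenerate transverse Hessian. The two defects are therefore comparable on all oriented planes. So the least area of a degree $d$ class, minus $vnd$, is comparable to $\mathcal E$.

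The upper bounds above now apply with $D=A/(vn)$. The lower bounds follow by counting covers of $L_0$, as in Step 5 of §4. ∎

## 6. The area function near infinity

From now on $S=\Sigma$, $\mathcal T=\mathcal T(\Sigma)$ and $N=6g-6$. Vectors in $\mathbb R^N$ carry the $\ell^1$ norm.

We first compute the twist derivatives of $F$ along a tall flat cylinder. The proof combines the Hamiltonian description of landslides in [BMS] with a WKB estimate in the spirit of [GMN].

**Lemma 6.1.** *Suppose $\Phi$ has a flat cylinder of large height $h$, whose core $\alpha$ has period $P_1+iP_2$ with $|P_1|,|P_2|\ge1$. Then*
$$\partial_\alpha F(\cdot,\rho)=\pm\ell_\rho(\alpha)\big(1+O(e^{-h/8})\big),\qquad\partial_\alpha F(\sigma,\cdot)=\pm\ell_\sigma(\alpha)\big(1+O(e^{-h/8})\big).$$
*The signs depend only on the sign of $P_1P_2$, and the constants only on $g$.*

*Proof.* Let $r$ be the flat distance to the zeros of $\Phi$. The Keller–Osserman estimate for (2.2) bounds $u$ on $\{r\ge1\}$. Comparison with the radial solution of $\Delta v=v$, followed by interior estimates, gives $u+|\nabla u|\le Ce^{-r/2}$ for large $r$.

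The set $\{r\le R\}$ has area at most $CR^2$. The middle circle $\alpha_0$ of the cylinder has an embedded unit collar, so its part with $r\le R$ has length at most $C(R+1)^2$. Since $r\ge h/2$ on $\alpha_0$,
$$\int_{\alpha_0}(u+|\nabla u|)\,|dz|\le C\epsilon,\qquad\epsilon:=e^{-h/8}.\tag{6.1}$$

Write $w_1+iw_2=e^{i\vartheta}z$. The metrics
$$\sigma_\vartheta=\tfrac12(\sigma+\rho)+\tfrac12\operatorname{Re}(e^{2i\vartheta}\Phi)=\cosh^2u\,dw_1^2+\sinh^2u\,dw_2^2$$
are hyperbolic by (2.2). Let $(T,JT)$ be the unit frame along the $\sigma$-geodesic $\alpha$. Since $b^{-1}=\operatorname{diag}(\coth u,\tanh u)$,
$$\frac{d}{d\vartheta}\Big|_0\ell_{\sigma_\vartheta}(\alpha)=-\int_\alpha dz_1(T)\,dz_2(T)\,ds=\int_\alpha\langle b^{-1}T,JT\rangle\,ds .$$
By (2.1), the last integral is $\partial_\alpha F(\cdot,\rho)$, up to a universal sign.

The holonomy of $\sigma_\vartheta$ has connection form
$$\frac12\begin{pmatrix}\cosh u\,dw_1&\sinh u\,dw_2\pm*du\\ \sinh u\,dw_2\mp*du&-\cosh u\,dw_1\end{pmatrix}.$$
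Along $\alpha_0$ this is $\frac12\operatorname{diag}(dw_1,-dw_1)$ plus an error. By (6.1), the error and its $\vartheta$-derivative have $L^1$ norm $O(\epsilon)$. Duhamel's formula, and its derivative at $\vartheta=0$, give for $\ell=\ell_{\sigma_\vartheta}(\alpha)$
$$\cosh\frac\ell2=\cosh\frac{P_1}2+O(\epsilon e^{|P_1|/2}),\qquad\frac{d\ell}{d\vartheta}\sinh\frac\ell2=-P_2\sinh\frac{P_1}2+O(\epsilon|P_2|e^{|P_1|/2}).$$
So $\ell_\sigma(\alpha)=|P_1|+O(\epsilon)$ and $\partial_\alpha F(\cdot,\rho)=\pm|P_2|(1+O(\epsilon))$. Exchanging $\sigma$ and $\rho$ completes the proof. ∎

Next we find enough cylinders to see every direction in $\mathcal T$. For a quadratic differential with simple zeros, let $H^-$ be the anti-invariant real homology of its orientation double cover. It has dimension $N$ and a nondegenerate intersection form. Periods on $H^-$ are local coordinates on the space of differentials. Each cylinder core $\alpha$ has an anti-invariant lift $\hat\alpha\in H^-$.

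**Lemma 6.2.** *There is a differential $\Phi_0$ with simple zeros and cylinder cores $\alpha_1,\dots,\alpha_N$ such that the $\hat\alpha_i$ form a basis of $H^-$, and the foliations $\xi_0=|dz_1|$ and $\eta_0=|dz_2|$ are filling and uniquely ergodic.*

*Proof.* Choose a differential maximizing the dimension of the span of its cylinder classes. Cylinders persist under perturbation, so this span is constant nearby.

A nearby differential with rational periods is a union of horizontal cylinders. Hence the Poincaré dual of $[dz_2]$ lies in the span. These classes are dense in an open set, so the span is $H^-$. The conditions on the foliations hold almost everywhere [Ma], so we can arrange them by perturbing. ∎

For a current $\tau$ put $\mathbf m(\tau)=(i(\tau,\alpha_j))_{j=1}^N$. Rescale $\xi_0,\eta_0$ so that $|\mathbf m(\xi_0)|=|\mathbf m(\eta_0)|=1$.

Quadratic differentials are parametrized homeomorphically by filling pairs $(\xi,\eta)$ of measured foliations [GM]. Near $\Phi_0$, the period coordinates are $(\mathbf m(\xi),\mathbf m(\eta))$, up to signs and a factor of two. So $\mathbf m$ is a local homeomorphism on measured laminations near $\xi_0$ and near $\eta_0$. We write
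$$x=\mathbf m(\sigma),\qquad y=\mathbf m(\rho).$$

**Lemma 6.3.** *For large $R$ there is an open set $U\subset\mathcal T$, containing all points of $\mathcal T$ close enough to $[\xi_0]$ in Thurston's compactification, which $x$ maps diffeomorphically onto the convex set*
$$\big\{x:\ |x|>R,\ \big|x/|x|-\mathbf m(\xi_0)\big|<1/R\big\}.$$
*These sets shrink to $[\xi_0]$ as $R\to\infty$. For a constant invertible matrix $\Omega$,*
$$\partial_{\alpha_i}x_j=\Omega_{ij}+O(e^{-c|x|})\quad\text{on }U.\tag{6.2}$$
*The same statements hold for a set $V$ at $[\eta_0]$, with coordinate $y$.*

*Proof.* At a crossing of the flat geodesics $\alpha_i,\alpha_j$, orient both so that $dz_1>0$, and regard them as based loops $a,a'$. The loop $a'a^{-1}$ backtracks in $z_1$, so
$$i(\xi_0,a'a^{-1})<i(\xi_0,a)+i(\xi_0,a').$$
Near $[\xi_0]$ it follows that $\ell(a'a^{-1})\le\ell(a)+\ell(a')-c|x|$. The angle $\vartheta$ between the oriented hyperbolic axes satisfies
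$$\cosh\frac{\ell(a'a^{\pm1})}2=\cosh\frac{\ell(a)}2\cosh\frac{\ell(a')}2\pm\sinh\frac{\ell(a)}2\sinh\frac{\ell(a')}2\cos\vartheta.\tag{6.3}$$
Hence $\cos\vartheta=1+O(e^{-c|x|})$. The cosine formula gives (6.2), where $\Omega_{ij}$ is the signed count of crossings for these orientations. This count is $\frac12\hat\alpha_i\cdot\hat\alpha_j$ when the lifts are oriented by $dz_1>0$. So $\Omega$ is invertible, and $x$ is a local diffeomorphism near $[\xi_0]$.

On a small compact neighbourhood of $[\xi_0]$, the map $(x/|x|,1/|x|)$ extends continuously to the boundary, and $[\xi_0]$ is the only preimage of $(\mathbf m(\xi_0),0)$. For large $R$, the restriction of $x$ over the stated convex set is therefore a proper local diffeomorphism, hence a trivial covering. Since $\overline{\mathcal T}$ is a closed ball, one sheet contains all points of $\mathcal T$ near $[\xi_0]$. Take it as $U$. ∎

**Proposition 6.4.** *For large $R$ there are a nondegenerate bilinear form $Q$ and a constant $\kappa$ such that, on $U\times V$,*
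$$F=Q(x,y)+\kappa+E,\qquad\frac{|E|}{|x||y|}+\frac{|\partial_xE|}{|y|}+\frac{|\partial_yE|}{|x|}\le Ce^{-c\min(|x|,|y|)}.\tag{6.4}$$
*Moreover,*
$$c\le F-x\cdot\partial_xF\le C\qquad\text{whenever }|x|\ge|y|.\tag{6.5}$$

*Proof.* Let $\xi=|dz_1|$ and $\eta=|dz_2|$ be the foliations of $\Phi$, and let $\nu$ be given by Lemma 2.1. We claim that, as $\sigma\to[\xi_0]$ and $\rho\to[\eta_0]$,
$$\xi/|x|\to\xi_0,\qquad\eta/|y|\to\eta_0,\qquad\nu/|y|\to\eta_0.\tag{6.6}$$
By (2.2) and Lemma 2.1, we have $i(\xi,\cdot)\le\ell_\sigma$, while $i(\eta,\cdot)$ and $i(\nu,\cdot)$ are at most $\ell_\rho$. So each of the three families is bounded, and its limits have zero intersection with $\xi_0$, $\eta_0$, $\eta_0$ respectively. By unique ergodicity, the limits are $a_1\xi_0$, $a_2\eta_0$, $a_3\eta_0$ with $0\le a_j\le1$.

Integrating $\cosh2u\le1+\sinh2u$ gives $F\le i(\xi,\eta)+4\pi n$. Also $F\le\ell_\sigma(\nu)+4\pi n$. Since $F\ge i(\sigma,\rho)$, all the $a_j$ equal 1. This proves (6.6).

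Thus, for large $R$, the differential $\Phi$ is obtained from one near $\Phi_0$ by applying the matrix $\operatorname{diag}(|x|,|y|)$. Every $\alpha_i$ is then the core of a cylinder of height at least $c\min(|x|,|y|)$. Lemma 6.1 and (6.2) give nondegenerate bilinear forms $Q_1,Q_2$ such that
$$dF=Q_1(dx,y)+Q_2(x,dy)$$
up to errors of the sizes allowed in (6.4). Rescaling $(x,y)$ to infinity shows that the right side is closed. So $Q_1=Q_2=:Q$.

Integration along $\{|x|=|y|\}$ shows that $F-Q$ tends to a constant $\kappa$ there, at the rate required. From any other point, move the larger of $x,y$ radially until the norms agree. This proves (6.4).

Fix a lamination $\nu$ projectively near $[\eta_0]$. In (6.4), divide by $|y|$ and let $\rho\to[\nu]$. By (2.3), and because Lipschitz bounds pass to limits, the function $e(x)=\ell_\sigma(\nu)-Q(x,\mathbf m(\nu))$ satisfies
$$|e|+|x||\partial_xe|\le C|\mathbf m(\nu)||x|e^{-c|x|}.$$
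After increasing $R$, (6.6) lets us apply this to the lamination of Lemma 2.1. Hence
$$x\cdot\partial_xF=x\cdot\partial_x\ell(\nu)=\ell_\sigma(\nu)+O(|x||y|e^{-c|x|}).$$
The error is arbitrarily small when $|x|\ge|y|$ and $R$ is large. Lemma 2.1(3) now gives (6.5). ∎

## 7. Proof of Theorem C

As in [LMN], a Kähler–Einstein metric on $\Sigma\times\Sigma$ may be written as $\lambda(\sigma\oplus\rho)$ with $\lambda>0$ and $\sigma,\rho$ hyperbolic. The genus $g$ Lagrangian classes are indexed by $\phi\in\operatorname{Map}(\Sigma)$, and their areas are $\lambda F(\sigma,\phi\rho)$. We must show that finitely many of these numbers determine $(\lambda,\sigma,\rho)$.

Let $\mathcal C$ consist of the $\alpha_i$, two simple curves $a,a'$ meeting once, and the curves $a'a^{\pm1}$. Increase $R$ so that $\ell_\rho(\gamma)\asymp|y|$ on $V$ for $\gamma\in\mathcal C$, and then fix $R$. On $V$, the length of any fixed curve is $O(|y|)$. Its $y$-derivative is bounded, by (6.2) and the cosine formula.

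The next lemma is a quantitative form of the projective injectivity of finitely many lengths, due to McShane and Parlier [MP].

**Lemma 7.1.** *There is $C_0$ with the following property. Let $\rho,\rho'\in V$ and $t=|y|$. For $\zeta,\zeta'\in\mathbb R^N_{>0}$ put*
$$\Theta=\max_{\gamma\in\mathcal C}\big|\ell_\rho(\gamma)\zeta-\ell_{\rho'}(\gamma)\zeta'\big|,\qquad\Delta=|\zeta-\zeta'|+|\zeta||y-y'| .$$
*If $\Theta\le e^{-C_0t}|\zeta|$, then $\Delta\le e^{C_0t}\Theta$.*

*Proof.* Put $s=|\zeta'|/|\zeta|$ and $\epsilon=\Theta/|\zeta|$. Then $|\ell_\rho-s\ell_{\rho'}|\le\epsilon$ on $\mathcal C$. It suffices to prove $|s-1|\le e^{Ct}\epsilon$. The curves $\alpha_i$ then bound $y-y'$, and after that $\zeta-\zeta'$.

For a hyperbolic metric, put $r_1=|\ell(a)-\ell(a')|/2$ and $r_4=(\ell(a)+\ell(a'))/2$. Let $r_2\le r_3$ be the half-lengths of $a'a^{\pm1}$. By (6.3),
$$\cosh r_4-\cosh r_3=\cosh r_2-\cosh r_1=\sinh\tfrac{\ell(a)}2\sinh\tfrac{\ell(a')}2\,(1-|\cos\vartheta|).$$
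The commutator of $a,a'$ is hyperbolic, so $\sinh\frac{\ell(a)}2\sinh\frac{\ell(a')}2\sin\vartheta>1$. For $\rho$, the displayed quantity and $r_4-r_3$ are therefore at least $e^{-Ct}$.

Now form $r_1,\dots,r_4$ from the numbers $s\ell_{\rho'}$, and set
$$G(\tau)=\log\frac{\int_{r_3}^{r_4}\sinh(\tau r)\,dr}{\int_{r_1}^{r_2}\sinh(\tau r)\,dr}.$$
The identity for $\rho'$ gives $G(1/s)=0$. If $C_0$ is large, the identity for $\rho$ gives $|G(1)|\le e^{Ct}\epsilon$.

The derivative $G'(\tau)$ is the difference of the averages of the increasing function $r\coth(\tau r)$ over the two intervals, with weight $\sinh(\tau r)$. So $G'>0$. At least half the weight of $[r_3,r_4]$ lies in its upper half, so $G'\ge e^{-Ct}$ on $[\frac12,2]$. Hence $|s-1|\le e^{Ct}\epsilon$. ∎

Dehn twists are used in [LMN] to recover products of lengths in the limit. We recover them from finitely many areas, with exponential accuracy.

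**Lemma 7.2.** *For each large $k$ there are a finite set $M_k\subset\operatorname{Map}(\Sigma)$ and vectors $a_{\gamma,\phi}\in\mathbb R^N$, for $\gamma\in\mathcal C$ and $\phi\in M_k$, with the following properties. The constants do not depend on $k$.*

1. *For $\phi\in M_k$ we have $\phi V\subset V$ and $|\mathbf m(\phi\rho)|\asymp k|y|$ on $V$.*
2. $\sum_\phi|a_{\gamma,\phi}|\le C/k$.
3. *On $U\times V$ we have $\sum_\phi a_{\gamma,\phi}F(\sigma,\phi\rho)=\ell_\rho(\gamma)\,x+E_\gamma$, where*
$$\frac{|E_\gamma|}{|x|}+|\partial_xE_\gamma|+\frac{|\partial_yE_\gamma|}{|x|}\le C|y|e^{-c\min(|x|,k|y|)}.$$

*Proof.* Fix $\gamma\in\mathcal C$. Its mapping class group orbit is dense in projective measured laminations. Choose $g_1,\dots,g_N$ so that the curves $g_j\gamma$ are projectively very near $[\eta_0]$ and the vectors $\mathbf m(g_j\gamma)$ form a basis. Put $\phi_{j,k}=g_jD_\gamma^k$.

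By (2.4), $\phi_{j,k}\rho\to[g_j\gamma]$ uniformly on $V$, and (1) holds for these elements. The cosine formula and (6.2) give $|\partial_y\mathbf m(\phi_{j,k}\rho)|\le Ck$.

Put $\delta=g_j^{-1}\alpha_i$, $m=i(\delta,\gamma)>0$ and $\ell=\ell_\rho(\gamma)$. Twisting inserts $m$ translations of length $k\ell$ into the holonomy of $\delta$. Hence
$$2\cosh\tfrac12\ell_{D^k_\gamma\rho}(\delta)=\sum_{l=0}^mc_l(\rho)\,e^{k(m-2l)\ell/2}.$$
Solving the Vandermonde system given by $k=0,\dots,m$ shows that $|c_l|+|\partial_yc_l|\le e^{C|y|}$. By (2.4), $c_0\ge e^{-\ell_\rho(\delta)/2}$. Since $\ell\ge c|y|$, taking logarithms gives, for large $k$,
$$\ell_{D^k_\gamma\rho}(\delta)=km\ell+2\log c_0+O_{C^1}(e^{-ck|y|}).$$
Therefore
$$\frac1k\big(\mathbf m(\phi_{j,2k}\rho)-\mathbf m(\phi_{j,k}\rho)\big)=\ell_\rho(\gamma)\,\mathbf m(g_j\gamma)+O_{C^1}(e^{-ck|y|}).$$

By (6.4), the function $\frac1k\big(F(\sigma,\phi_{j,2k}\rho)-F(\sigma,\phi_{j,k}\rho)\big)$ equals $\ell_\rho(\gamma)\,Q(x,\mathbf m(g_j\gamma))$, up to an error of the size in (3). The linear forms $Q(\cdot,\mathbf m(g_j\gamma))$ are a basis. So fixed linear combinations of these functions give (2) and (3). ∎

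**Proposition 7.3.** *There are a finite set $M\subset\operatorname{Map}(\Sigma)$ and $K>0$ with the following property. Suppose $(\lambda,\sigma,\rho)$ and $(\lambda',\sigma',\rho')$ in $\mathbb R_{>0}\times U\times V$ satisfy*
$$\min(|x|,|x'|)\ge K\min(|y|,|y'|),\qquad\lambda F(\sigma,\phi\rho)=\lambda'F(\sigma',\phi\rho')\quad(\phi\in M).$$
*Then the two triples are equal.*

*Proof.* We make three choices, in order.

* Using Lemma 7.2(1), choose $\psi$ with $\psi V\subset V$ such that $\hat y=\mathbf m(\psi\rho)$ satisfies $|\hat y|\ge|y|$ and $c|\hat y|\ge(C_0+1)|y|$ on $V$. Here $c$ is the exponent in (6.4).
* Choose $k$ large, and put $M=M_k\cup M_k\psi\cup\{\psi\}$.
* Choose $K$ much larger than $k$.

The constants below may depend on $\psi$, but not on $k$ or $K$. Assume $t=|y|\le|y'|$. Put $\zeta=\lambda x$ and $\zeta'=\lambda'x'$, and define $\Theta,\Delta$ as in Lemma 7.1.

**Step 1: the pairs $(\zeta,y)$ and $(\zeta',y')$ are close.** By Lemma 7.2, the function
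$$\ell_\rho(\gamma)\zeta+\lambda E_\gamma(\zeta/\lambda,y)\tag{7.1}$$
has the same value at the two triples. At each triple, its second term is at most $Ce^{-ckt}$ times its first in norm. So $\Theta\le Cte^{-ckt}|\zeta|$. For large $k$, Lemma 7.1 gives
$$\Delta\le e^{C_0t}\Theta\le|\zeta|.\tag{7.2}$$

Join the triples by a straight segment in the coordinates $(\lambda,\zeta,y)$. Along it, $\zeta/\lambda$ is a convex combination of $x$ and $x'$. So the segment stays in $\mathbb R_{>0}\times U\times V$. On it we have $|x|\ge Kt$ and $t\le|y|\le t+1$, and the norm of $\zeta$ is at most twice its initial value. By the choice of $K$, (6.5) applies along the segment to $(\sigma,\phi\rho)$ for every $\phi\in M$.

**Step 2: their distance is controlled by $\lambda-\lambda'$.** At fixed $(\zeta,y)$, the $\lambda$-derivative of (7.1) is
$$\sum_\phi a_{\gamma,\phi}\,(F-x\cdot\partial_xF)(\sigma,\phi\rho).$$
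By (6.5) and Lemma 7.2(2), this is $O(1/k)$. Integrate the differential of the second term of (7.1) along the segment, using Lemma 7.2(3) for the other derivatives. We get
$$\Theta\le\frac Ck|\lambda-\lambda'|+Cte^{-ckt}\Delta.\tag{7.3}$$
For large $k$, (7.2) and (7.3) imply
$$\Delta\le\frac Ck\,e^{C_0t}|\lambda-\lambda'|.\tag{7.4}$$

The argument for (7.3) also applies with $\psi\rho$ in place of $\rho$, using the classes in $M_k\psi$. Taking $\gamma=\alpha_i$ and using (7.4), we obtain $|\hat y_i\zeta-\hat y_i'\zeta'|\le\frac Ck|\lambda-\lambda'|$ for each $i$. Hence
$$|Q(\zeta,\hat y)-Q(\zeta',\hat y')|\le\frac Ck|\lambda-\lambda'|.\tag{7.5}$$

**Step 3: the Einstein constants agree.** Consider
$$G=\lambda F(\sigma,\psi\rho)-Q(\zeta,\hat y)=\lambda\big(\kappa+E(\zeta/\lambda,\hat y)\big).$$
Since $\psi\in M$, (7.5) bounds the change of $G$ along the segment by $\frac Ck|\lambda-\lambda'|$.

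On the other hand, $\partial_\lambda G\ge c$ by (6.5). By (6.4), the choice of $\psi$ and (7.4), the $\zeta$- and $y$-derivatives contribute at most
$$Ce^{-C_0t}\Delta\le\frac Ck|\lambda-\lambda'|$$
to this change. So $c|\lambda-\lambda'|\le\frac Ck|\lambda-\lambda'|$. For large $k$ this forces $\lambda=\lambda'$, and then (7.4) gives $\Delta=0$. ∎

*Proof of Theorem C.* Suppose no finite set suffices. Then there are distinct triples $(\lambda_j,\sigma_j,\rho_j)$ and $(\lambda_j',\sigma_j',\rho_j')$ such that, for each fixed $\phi$, their areas agree for all large $j$.

Fix $\sigma_*\in\mathcal T$ and put $\|\sigma\|=i(\sigma,\sigma_*)$. Since $F(\sigma,\phi\rho)=F(\rho,\phi^{-1}\sigma)$, we may exchange the factors. After passing to a subsequence and relabelling, we may assume that $\|\rho_j\|$ is the least of the four norms. We may also assume that each of the four metrics, divided by its norm, converges to a nonzero current.

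Choose a simple closed curve $\beta$ very near $[\eta_0]$ that has positive intersection with the limits of $\rho_j$ and $\rho_j'$. By (2.4), a fixed large power $g_2$ of $D_\beta$ sends $\rho_j$ and $\rho_j'$ into $V$ for all large $j$, and
$$|\mathbf m(g_2\rho_j)|\le C\|\rho_j\|.$$
In the same way, a much larger power $g_1$ of a twist about a curve near $[\xi_0]$ sends $\sigma_j$ and $\sigma_j'$ into $U$, with
$$\min\big(|\mathbf m(g_1\sigma_j)|,|\mathbf m(g_1\sigma_j')|\big)\ge K|\mathbf m(g_2\rho_j)|.$$

Finally, $F(g_1\sigma,\phi g_2\rho)=F(\sigma,g_1^{-1}\phi g_2\rho)$. So for large $j$ the translated triples satisfy the hypotheses of Proposition 7.3. They are therefore equal, a contradiction. ∎
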